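# Ergodic Properties of Disordered Harmonic Crystals with One Anharmonic Atom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the infinite quantum harmonic crystal with an arbitrary bounded, strictly positive force matrix $V$, and add a potential $U(x_0)$ of arbitrary size at one site. The function $U$ is either a non-constant member of a bounded analytic class, or a polynomial of degree at least four that is bounded below. We assume only that the spectral measure of $V$ at that site is not purely singular. Then, at every temperature, the Gibbs state is ergodic if and only if no eigenvector of $V$ vanishes at the site. Mixing is characterized in the same way. Thus one anharmonic atom can make a crystal mixing even when its harmonic part has dense point spectrum. No smallness condition and no dispersive estimate is used.

## 1. Introduction

The subject of this paper is the long time behaviour of the quantum crystal with formal Hamiltonian
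$$H=\tfrac12|\xi|^2+\langle Vx,x\rangle+U(x_0),\qquad x=(x_j)_{j\in\mathbb Z^d}.\tag{1.1}$$

For $U=0$, Graffi and Martinez [GM] proved quantum counterparts of the classical theorems of Lanford and Lebowitz [LL]. Under decay conditions on $V$, the Gibbs state is ergodic if $V$ has no point spectrum, and mixing if the spectrum is absolutely continuous (for mixing see also [Be]). They raised the question of nonlinear equations of motion, for which they announced results only as formal series in $\hbar$. The linear theory cannot accommodate point spectrum, since the occupation number of each eigenmode is conserved. This rules out typical disordered crystals, which have infinitely many localized modes.

The closest nonlinear result is due to Fidaleo and Liverani [FL], who treated a chain with one weakly anharmonic particle. Related oscillator models were studied by Maassen [Ma], Spohn [Sp] and Könenberg [Ko]. These works sum the Dyson series over all times, and the optimal form of the underlying estimate is given by Maassen and Botvich [MB]. The method needs $U$ to be small; as noted in [MB], it cannot reach non-convex total potentials. It also needs an integrable free commutator function at the impurity, which forces the spectral measure there to be absolutely continuous with continuous density. For classical systems coupled to a wave field, a non-perturbative theory was developed by Jakšić and Pillet [JP].

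We remove both restrictions. Suppose that the spectral measure of $V$ at the site $0$ has a non-zero absolutely continuous part, however small and irregular. For the potentials described in the abstract, and at every temperature, we prove
$$\text{ergodicity}\iff\text{no eigenvector of }V\text{ vanishes at }0.\tag{1.2}$$
If the singular subspace of $V$ lies in the cyclic subspace of that site, we obtain mixing. For bounded $U$ this takes the form used in [GM]:
$$\lim_{t\to\infty}\lim_{m\to\infty}\omega_{\beta,m}(e^{itH_m}Ae^{-itH_m}B)=\lim_{m\to\infty}\omega_{\beta,m}(A)\cdot\lim_{m\to\infty}\omega_{\beta,m}(B).\tag{1.3}$$
Here $H_m$ and $\omega_{\beta,m}$ are the finite volume Hamiltonian and Gibbs state, and $A,B$ are any bounded local observables.

**Remark 1.** The conclusion is not the persistence of a property of the harmonic crystal. That crystal may have infinitely many constants of the motion, and the impurity destroys all of them.

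**Remark 2.** The proof has three stages.

1. Incoming and outgoing fields exist on a set $K$ of frequencies of positive measure. They commute with every weak limit point $X$ of an evolved observable.
2. The response of the impurity is causal. From this we deduce that $X$ commutes with the Fourier components of $U''(x_0(t))$ in an interval of frequencies.
3. Each further derivative of $U$ shifts this interval by $K$. Eventually all frequencies are reached, and $X$ must be a scalar.

Several tools are borrowed. Asymptotic fields are used as in Høegh-Krohn [HK] and Robinson [Ro], and their commutators are reduced to retarded functions in the manner of [LSZ]. Lemma 3.3 adapts the trace class argument of Rosenblum and Pearson [RS, §XI.3]. The functions in Lemma 3.5 are Carleman's quenching functions, in the Goluzin–Krylov form [Ai]. These last two tools are needed because $K$ may be nowhere dense, in which case no non-zero integrable function has its Fourier transform supported in $K$.

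Section 2 contains the assumptions and results. The main theorem is proved in §3 for bounded potentials and in §4 for polynomials. Finite volumes are treated in §5 and disordered crystals in §6. The Appendix lists the quoted facts on KMS states and proves three technical lemmas.

## 2. Assumptions and Statement of the Results

Let $\mathfrak h=\ell^2(\mathbb Z^d)$, with scalar product antilinear in the first argument and standard basis $(e_j)$. Fix a real, finitely supported $v\neq0$. We replace $x_0$ in (1.1) by $Q=\sum_jv_jx_j$, so that an anharmonic bond is also allowed. Our assumptions are:

- **(H1)** $V$ is real symmetric, and $\varepsilon\le V\le M$ for some $0<\varepsilon<M<\infty$.
- **(H2)** The spectral measure of $V$ in the vector $v$ is not purely singular.
- **(H3)** $U$ is real and non-constant, and one of the following holds:
  - **(a)** $U(y)=\int e^{i\kappa y}d\eta(\kappa)$, where $\int e^{a|\kappa|}d|\eta|(\kappa)<\infty$ for some $a>0$;
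  - **(b)** $U$ is a polynomial of degree $p\ge4$ that is bounded below. We normalize it so that $U\geq0$.

Case (a) includes $g\cos y$ and $ge^{-y^2}$ for every real $g\ne0$, and hence produces wells of any depth and barriers of any height.

Set $h=(2V)^{1/2}$ and $w=h^{-1/2}v$. Let $W(f)=e^{i\varphi(f)}$, $f\in\mathfrak h$, be Weyl operators, with $[\varphi(f),\varphi(g)]=i\,\mathrm{Im}\langle f,g\rangle$. Then
$$x_j=\varphi(h^{-1/2}e_j),\qquad \xi_j=\varphi(ih^{1/2}e_j),\qquad Q=\varphi(w).$$
The harmonic dynamics and its Gibbs state at inverse temperature $\beta$ are
$$\tau_t(W(f))=W(e^{ith}f),\qquad\omega_0(W(f))=\exp\big(-\tfrac14\langle f,\coth(\beta h/2)f\rangle\big).$$
In the GNS representation of $\omega_0$ the Weyl operators generate a factor $\mathfrak M$ with separable predual [AW].

For $P=P^*\in\mathfrak M$, denote by $\tau^P$ the perturbed dynamics and by $\omega_P$ its faithful normal KMS state [BR, §5.4.1]. In case (a) we put $(\alpha,\omega)=(\tau^{U(Q)},\omega_{U(Q)})$. In case (b), $(\alpha,\omega)$ is the limit of these pairs along bounded truncations of $U$; see Lemma 4.1.

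The system $(\mathfrak M,\alpha,\omega)$ is *ergodic* if its only invariant elements are the scalars. It is *mixing* if
$$\omega(\alpha_t(A)B)\to\omega(A)\omega(B)\quad(|t|\to\infty)\qquad\text{for all }A,B\in\mathfrak M.$$
Mixing is equivalent to the return of every normal state to $\omega$. Let $\mathfrak k$ be the closed span of the vectors $V^nv$, $n\geq0$.

**Theorem 2.1.** *Assume (H1)–(H3) and let $\beta>0$. Then:*

*(i) the system is ergodic if and only if $V$ has no eigenvector orthogonal to $v$;*

*(ii) the system is mixing if and only if $\langle f,e^{ith}f\rangle\to0$ as $t\to\infty$ for every $f\perp\mathfrak k$. This holds in particular if $\mathfrak k$ contains the singular subspace of $V$.*

**Remarks.**

1. The quantity $\langle f,e^{ith}f\rangle$ with $f\perp\mathfrak k$ concerns only modes that are exactly decoupled from the impurity. No condition is placed on the singular spectrum inside $\mathfrak k$.
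2. (H2) cannot simply be omitted. If $v$ is an eigenvector of $V$, the impurity is an isolated oscillator and its energy is conserved. We do not treat purely singular measures of infinite support, and we obtain no rate of mixing.

We now pass to finite volumes. Let $V_m$ be the restriction of $V$ to the box $|j|_\infty\le m$, and let $H_m$ be the corresponding Schrödinger operator (1.1), with potential $U(Q)$. Write
$$\omega_{\beta,m}(A)=\frac{\mathrm{Tr}(Ae^{-\beta H_m})}{\mathrm{Tr}\,e^{-\beta H_m}},\qquad A_m(t)=e^{itH_m}Ae^{-itH_m}.$$
Let $(f_\zeta)$ be a family of vectors with $\int|f_\zeta\rangle\langle f_\zeta|\,d\theta_m(\zeta)=1$, for instance the coherent states. Following [GM], set
$$g_\zeta=\frac{e^{-\beta H_m/2}f_\zeta}{\|e^{-\beta H_m/2}f_\zeta\|},\qquad d\nu_m(\zeta)=\frac{\|e^{-\beta H_m/2}f_\zeta\|^2}{\mathrm{Tr}\,e^{-\beta H_m}}\,d\theta_m(\zeta).$$

**Theorem 2.2.** *Assume (H1), (H2) and (H3)(a). Let $A,B$ be bounded operators acting on finitely many sites. Then $\omega_{\beta,m}(A_m(t)B)\to\omega(\alpha_t(A)B)$ as $m\to\infty$, and:*

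*(i) under the condition in Theorem 2.1(i),*
$$\lim_{T\to\infty}\limsup_{m\to\infty}\int\Big|\frac1T\int_0^T\langle g_\zeta,A_m(t)g_\zeta\rangle\,dt-\omega(A)\Big|^2d\nu_m(\zeta)=0;$$

*(ii) under the condition in Theorem 2.1(ii), formula (1.3) holds.*

Our last result concerns disordered pinning. Here $-\Delta\geq0$ is the lattice Laplacian.

**Theorem 2.3.** *Let $v=e_0$ and $V=-\Delta+\varepsilon+u$, where $u=(u_j)$ is bounded and non-negative. The system is mixing, for all $\beta>0$ and all $U$ satisfying (H3), in the following cases:*

*(i) $d=1$ and $u_j=0$ for $j<0$, the other $u_j$ being arbitrary;*

*(ii) almost surely, when the $u_j$ are independent and identically distributed with a density, provided $V$ almost surely has some absolutely continuous spectrum.*

**Remark.** In (i), $V$ can have infinitely many eigenvalues, as for $u_j=1/(1+j)$, $j\ge0$. The proviso in (ii) is established in the recent preprint [O] for $d\ge3$ and $u_j$ uniform on a sufficiently short interval. It is also shown there that $V$ then has an interval of pure point spectrum. That crystal is therefore not ergodic for $U=0$, and becomes mixing when a single term $gx_0^4$, $g>0$, is added. Nothing else in this paper depends on [O].

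## 3. Proof of Theorem 2.1: Bounded Potentials

Everything up to and including Proposition 3.7 holds in both cases of (H3).

**Reduction.** The splitting $\mathfrak h=\mathfrak k\oplus\mathfrak k^\perp$ is invariant under $h$, and $w\in\mathfrak k$. So our system is the tensor product of the perturbed system over $\mathfrak k$ and the harmonic system over $\mathfrak k^\perp$.

The GNS generator of the harmonic factor is the second quantization of $h\oplus(-\bar h)$. That factor is therefore ergodic exactly when $h$ has no eigenvector in $\mathfrak k^\perp$, and mixing exactly when $e^{ith}\to0$ weakly on $\mathfrak k^\perp$. Tensoring with a mixing system affects neither property. It remains to prove that *the system over $\mathfrak k$ is mixing*.

We may thus take $\mathfrak h=L^2(\mu)$, with $h$ the multiplication by $k$ and $w=1$. Here $\mu$ has compact support in $(0,\infty)$, and by (H2) the density $\rho$ of its absolutely continuous part is not a.e. zero.

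**A Hilbert space of observables.** Represent $\omega$ by a cyclic and separating vector $\Omega$. Let $\mathcal L$ be the completion of $\mathfrak M$ for the scalar product
$$(A|B)=\omega(A^*B)+\omega(BA^*),$$
with norm $\|\cdot\|_\#$. The map $A\mapsto A\Omega$ remains injective on $\mathcal L$, because the Tomita operator is closable. The dynamics extends to a unitary group $\alpha_t=e^{itL}$ on $\mathcal L$. A self-adjoint operator affiliated with $\mathfrak M$ and defined on $\Omega$ gives an element of $\mathcal L$, namely the limit of its spectral truncations.

Let $\mathfrak A\subset\mathfrak M$ be the $*$-algebra of elements with compact spectrum for $\alpha$. It is dense in $\mathcal L$, and its elements are entire analytic. By the KMS condition, left and right multiplication by $C\in\mathfrak A$ are bounded on $\mathcal L$, with bounds depending only on $\|C\|$ and $\|\alpha_{\pm i\beta/2}(C)\|$. Hence
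$$\omega(CAB):=\langle(CA)^*\Omega,B\Omega\rangle,\qquad\Gamma_C(A,B):=\omega(CAB)-\omega(CBA)$$
are bounded bilinear forms on $\mathcal L\times\mathcal L$. Their bounds are unchanged when $C$ is replaced by $\alpha_tC$, and
$$\Gamma_{\alpha_tC}(\alpha_tA,\alpha_tB)=\Gamma_C(A,B).$$
The sign $\lesssim$ will hide constants that never depend on time variables, on the index $n$, or on the functions $f$ and $c$ below.

Put $F=U'(Q)$ and $F(t)=\alpha_tF$. Call $G$ *admissible* if it is bounded with all its derivatives or, in case (b), if it is a polynomial.

**Lemma 3.1.** *The map $f\mapsto\varphi(f)\in\mathcal L$ is real linear, and $\|\varphi(f)\|_\#\lesssim\|f\|$. With $c_f(s)=\mathrm{Im}\langle f,e^{ish}w\rangle$, we have*
$$\alpha_t\varphi(e^{-ith}f)-\varphi(f)=\int_0^tc_f(s)F(s)\,ds.\tag{3.1}$$
*For $C\in\mathfrak A$ and admissible $G$,*
$$\begin{aligned}\Gamma_C(\varphi(f),G(Q))&=ic_f(0)\,\omega(CG'(Q)),\\ \Gamma_C(\varphi(f),\varphi(g))&=i\,\mathrm{Im}\langle f,g\rangle\,\omega(C),\\ \Gamma_C(\varphi(f),W(g))&=-\mathrm{Im}\langle f,g\rangle\,\omega(CW(g)).\end{aligned}\tag{3.2}$$

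*Proof.* See the Appendix.

**Limit points.** Let $\mathcal X$ be the set of $\sigma$-weak limit points of $\alpha_t(A)$ as $|t|\to\infty$, where $A$ ranges over $\mathfrak A$. This set is $\alpha$-invariant. It lies in $\mathfrak A$, since spectral subspaces are $\sigma$-weakly closed.

It suffices to show that $\mathcal X$ consists of scalars. Indeed, $\alpha_t(A)$ then tends weakly to $\omega(A)$ for all $A\in\mathfrak A$, and mixing follows by density in $\mathcal L$. Define
$$\mathcal N=\{A\in\mathcal L:[X,A]=0\ \text{for all }X\in\mathcal X\},$$
$$\mathcal C=\{C\in\mathfrak A:\omega(CAB)=0\ \text{for all }A,B\in\mathcal N\}.$$
Both spaces are $\alpha$-invariant, and $\mathcal N$ is closed and contains $1$. In particular $\omega(C)=0$ for $C\in\mathcal C$. Let $\mathrm d(A)$ be the distance from $A$ to $\mathcal N$.

**Lemma 3.2.** *An element $A\in\mathcal L$ belongs to $\mathcal N$ if and only if $\omega(CA)=0$ for all $C\in\mathcal C$. Moreover, for $C\in\mathcal C$,*
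$$|\Gamma_{\alpha_tC}(A,B)|\lesssim \mathrm d(A)\|B\|_\#+\|A\|_\#\,\mathrm d(B).\tag{3.3}$$

*Proof.* For $X\in\mathcal X$ and $C_0\in\mathfrak A$, put $C=C_0X-\alpha_{-i\beta}(X)C_0$. The KMS condition gives
$$\omega(CA)=\omega(C_0[X,A]),\qquad\omega(CAB)=\omega(C_0[X,A]B)+\omega(C_0A[X,B]),$$
first on $\mathfrak M$ and then on $\mathcal L$ by continuity. The second identity shows that $C\in\mathcal C$. Since $C_0$ is arbitrary, the first proves the "if" part. The converse follows by taking $B=1$ in the definition of $\mathcal C$. Finally, (3.3) holds because $\Gamma_{\alpha_tC}$ is bounded and vanishes on $\mathcal N\times\mathcal N$. $\square$

**Asymptotic fields.** The function $S(r)=(F|F(r))$ is real, even and positive definite. So
$$\hat S(z)=\int_0^\infty e^{izr}S(r)\,dr$$
is a Cauchy transform of a finite measure, and $\sup_{0<y\le1}|\hat S(k+iy)|<\infty$ for almost every $k$.

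We can therefore choose $\delta_0>0$ and a compact set $K_+\subset(0,\infty)$ of positive Lebesgue measure with the following properties. The singular part of $\mu$ gives $K_+$ no mass, and on $K_+$ we have $\rho\ge\delta_0$ and $\sup_{0<y\le1}|\hat S(k+iy)|\le\delta_0^{-1}$. After removing a null set, we may also assume that every neighbourhood of a point of $K_+$ meets $K_+$ in positive measure.

Put $K=K_+\cup(-K_+)$. The bound on $\hat S$ holds on all of $K$, since $S$ is real. Let $\mathcal K$ be the space of functions
$$c(t)=\int_K\chi(k)e^{-ikt}dk,\qquad\chi\in L^2(K).$$
A real $c\in\mathcal K$ equals $c_f$, where $f=-2i\chi/\rho$ on $K_+$ and $f=0$ elsewhere. Set $\Phi[c]=\varphi(f)$, and extend $\Phi$ complex linearly to $\mathcal K$. Then $\|\Phi[c]\|_\#\lesssim\|c\|_2$, and (3.1) becomes
$$\alpha_t\Phi[c(\cdot+t)]-\Phi[c]=\int_0^tc(s)F(s)\,ds.\tag{3.4}$$

**Lemma 3.3.** *The limits $\Phi^\pm[c]=\lim_{t\to\pm\infty}\alpha_t\Phi[c(\cdot+t)]$ exist in $\mathcal L$. They satisfy $\alpha_s\Phi^\pm[c]=\Phi^\pm[c(\cdot-s)]$ and*
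$$\|\Phi^\pm[c]-\Phi[c]\|_\#^2\lesssim\|c\|_{L^2(\mathbb R_\pm)}\|c\|_2.\tag{3.5}$$

*Proof.* We treat the sign $+$; the other case is symmetric. Write $\Phi_t=\alpha_t\Phi[c(\cdot+t)]$, which is bounded in $t$. For $a\in\mathbb R$ and $0<y\le1$, (3.4) gives
$$y\int_a^\infty e^{-y(t-a)}\Phi_t\,dt=\Phi_a+I,\qquad I=\int_a^\infty e^{-y(t-a)}c(t)F(t)\,dt.$$
Ordering the two time variables, we find
$$\|I\|_\#^2=2\,\mathrm{Re}\int_a^\infty e^{-2y(s-a)}\,\overline{c(s)}\Big(\int_K\chi(k)\hat S(-k+iy)e^{-iks}dk\Big)ds.$$
By Plancherel's theorem,
$$\|I\|_\#^2\le2\delta_0^{-1}\|c\|_{L^2(a,\infty)}\|c\|_2 .$$
The Abel means of $\Phi_t$ have a weak limit $\Phi^+$ along some sequence $y\to0$, and this limit does not depend on $a$. So $\|\Phi^+-\Phi_a\|_\#^2$ obeys the same bound. Letting $a\to\infty$ proves convergence, and $a=0$ gives (3.5). The covariance follows from the definition. $\square$

**Lemma 3.4.** *$\Phi^\pm[c]\in\mathcal N$ for every $c\in\mathcal K$.*

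*Proof.* Fix a sign and $C\in\mathfrak A$. There is $Y\in\mathcal L$ with $\Gamma_C(\Phi^\pm[c],B)=(Y|B)$ for all $B\in\mathcal L$. As $t\to\pm\infty$,
$$(Y|\alpha_tW(g))=\Gamma_{\alpha_{-t}C}(\Phi[c(\cdot+t)],W(g))+o(1).$$
The right side tends to zero by (3.2) and the Riemann–Lebesgue lemma. The Weyl operators are total in $\mathcal L$, so $(Y|\alpha_tB)\to0$ for all $B$, in this time direction.

In particular $(Y|\alpha_tY)\to0$, and by complex conjugation this holds in both directions. Hence $(Y|\alpha_tB)\to0$ in both directions for all $B$: this is clear for $B=\alpha_sY$, and trivial for $B$ orthogonal to all such vectors.

It follows that $\omega(C[\Phi^\pm[c],X])=(Y|X)=0$ for every $X\in\mathcal X$. Since $C$ is arbitrary, the commutator vanishes. $\square$

**Causality.** For $\mathrm{Im}\,z>0$ write $\hat c(z)=\int_0^\infty e^{izr}c(r)\,dr$. The next lemma provides wave packets that are almost absent in the past, but are not too small in the future.

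**Lemma 3.5.** *Let $K_1\subset K$ be compact and of positive measure. There are a non-empty open set $D$ in the upper half-plane and functions $c_n\in\mathcal K$, with $\chi$ supported in $K_1$, such that*
$$\|c_n\|_2\le1,\qquad\|c_n\|_{L^2(\mathbb R_-)}\le e^{-n},\qquad|\hat c_n(z)|\gtrsim e^{-n/5}.$$
*The last bound holds uniformly on each compact subset of $D$, for $n$ large.*

*Proof.* See the Appendix.

For $A=G(Q)$ with $G$ admissible, put $A'=G'(Q)$ and
$$R_A(C,z)=i\,\omega(CA')-\int_0^\infty e^{izr}\,\Gamma_C(F(-r),A)\,dr.\tag{3.6}$$
This function is analytic for $\mathrm{Im}\,z>0$, and tends to $i\omega(CA')$ as $\mathrm{Im}\,z\to\infty$. By (3.4),
$$\alpha_{-t}\Phi[c]=\Phi[c(\cdot+t)]-\int_0^tc(s)F(s-t)\,ds.$$
Applying (3.2) and taking the Laplace transform gives
$$\int_0^\infty e^{izt}\,\Gamma_C(\alpha_{-t}\Phi[c],A)\,dt=\hat c(z)R_A(C,z).\tag{3.7}$$

Now let $\tilde c(t)=c(-t)$, which is again in $\mathcal K$. By (3.4),
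$$\Phi[\tilde c]=\alpha_{-t}\Phi[\tilde c(\cdot-t)]+\int_0^tc(s)F(-s)\,ds.$$
Let $C\in\mathcal C$. Then $\Gamma_C$ vanishes on two fields taken at the same time, by (3.2) and $\omega(C)=0$. Therefore
$$\Gamma_C(\alpha_{-t}\Phi[c],\Phi[\tilde c])=\int_0^tc(s)\,\Gamma_{\alpha_sC}(\alpha_{s-t}\Phi[c],F)\,ds,$$
and (3.7) yields
$$\int_0^\infty e^{izt}\,\Gamma_C(\alpha_{-t}\Phi[c],\Phi[\tilde c])\,dt=\hat c(z)\int_0^\infty e^{izs}c(s)R_F(\alpha_sC,z)\,ds.\tag{3.8}$$

**Spectral gaps.** For $A\in\mathcal L$, let $\mathrm{Gap}(A)$ be the largest open set $O\subset\mathbb R$ such that $\psi(L)A\in\mathcal N$ for all $\psi\in C_c^\infty(O)$. It is the complement of the spectral support of the component of $A$ orthogonal to $\mathcal N$. In particular $\mathrm{Gap}(A)=\mathbb R$ means that $A\in\mathcal N$.

If $\psi(\lambda)=\int g(t)e^{it\lambda}dt$, put $C_\psi=\int g(t)\,\alpha_{-t}C\,dt$. Then $C_\psi\in\mathcal C$ whenever $C\in\mathcal C$, and $\omega(C\psi(L)A)=\omega(C_\psi A)$.

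**Proposition 3.6.** *$0\in\mathrm{Gap}(U''(Q))$.*

*Proof.* Apply Lemma 3.5 with $K_1=K$. Choose $z_0$ and $\delta>0$ such that the closed disc of radius $3\delta$ about $z_0$ lies in $D$. Fix $z$ with $|z-z_0|<\delta$, and let $C\in\mathcal C$ and $\psi\in C_c^\infty(-\delta,\delta)$.

Use (3.5) with the sign $-$ for $c_n$ and with the sign $+$ for $\tilde c_n$. Together with Lemma 3.4 this gives
$$\mathrm d(\Phi[c_n])+\mathrm d(\Phi[\tilde c_n])\lesssim e^{-n/2}.$$
Let $y(t)=R_F(\alpha_tC,z)$, a bounded continuous function. From (3.3), and (3.8) applied to $\alpha_{-t}C$, we get
$$\sup_t\Big|\int_0^\infty e^{izs}c_n(s)\,y(s-t)\,ds\Big|\lesssim e^{-n/2+n/5}.\tag{3.9}$$

To undo the convolution, define $g_n$ by
$$\frac{\psi(\lambda)}{\hat c_n(z-\lambda)}=\int g_n(t)e^{it\lambda}dt.$$
By Cauchy's estimate for $1/\hat c_n$ on the disc, the left side has Sobolev $H^1$ norm $\lesssim e^{n/5}$. Hence $\|g_n\|_1\lesssim e^{n/5}$. Comparing Fourier transforms shows that
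$$\int_0^\infty g_n(t+s)e^{izs}c_n(s)\,ds=g(t).$$
So the integral in (3.9), integrated against $g_n(t)\,dt$, equals $\int g(t)y(-t)\,dt=R_F(C_\psi,z)$. We conclude that
$$|R_F(C_\psi,z)|\lesssim e^{-n/2+2n/5}\to0 .$$

Thus $R_F(C_\psi,\cdot)$ vanishes near $z_0$, and hence identically. Letting $\mathrm{Im}\,z\to\infty$ gives $\omega(C_\psi U''(Q))=0$. By Lemma 3.2, $(-\delta,\delta)\subset\mathrm{Gap}(U''(Q))$. $\square$

**Proposition 3.7.** *Let $A=G(Q)$ with $G$ admissible. Then*
$$\mathrm{Gap}(A)+K\subset\mathrm{Gap}(A').\tag{3.10}$$
*Moreover, each point of $\mathrm{Gap}(A)+K$ has a neighbourhood $O$ such that*
$$\Gamma_{C_\psi}(F(-r),A)=0\qquad\text{for }r\ge0,\ C\in\mathcal C,\ \psi\in C_c^\infty(O).\tag{3.11}$$

*Proof.* Let $k_0\in K$ and suppose that $(\lambda_0-3\delta,\lambda_0+3\delta)\subset\mathrm{Gap}(A)$. Put
$$K_1=K\cap[k_0-\delta,k_0+\delta],\qquad O=(k_0+\lambda_0-\delta,\,k_0+\lambda_0+\delta).$$
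Take $c_n$ from Lemma 3.5 and consider the bounded continuous function
$$\Theta(s,t)=\Gamma_{C_\psi}(\alpha_s\Phi^-[c_n],\alpha_tA).$$
Write it, in the sense of distributions, as a superposition of exponentials $e^{i(ks+\lambda t)}$. The frequencies that occur satisfy three conditions:

- $k\in K_1$, by the covariance in Lemma 3.3;
- $\lambda\notin\mathrm{Gap}(A)$, because $\Phi^-[c_n]\in\mathcal N$ and $\Gamma_{C_\psi}$ vanishes on $\mathcal N\times\mathcal N$;
- $k+\lambda\in\mathrm{supp}\,\psi$, because $\Theta(s+r,t+r)=\Gamma_{\alpha_{-r}C_\psi}(\alpha_s\Phi^-[c_n],\alpha_tA)$.

These conditions are incompatible, so $\Theta=0$. By (3.5),
$$|\Gamma_{C_\psi}(\alpha_{-t}\Phi[c_n],A)|\lesssim e^{-n/2}.$$
Then (3.7) gives $|R_A(C_\psi,z)|\lesssim e^{-n/2+n/5}$ for $z\in D$. Hence $R_A(C_\psi,\cdot)$ vanishes identically. Letting $\mathrm{Im}\,z\to\infty$ gives (3.10), and uniqueness of the Laplace transform then gives (3.11). $\square$

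**End of the proof in case (a).** By the two propositions, $\mathrm{Gap}(U^{(n+2)}(Q))$ contains the $n$-fold sum $K+\dots+K$. By Steinhaus' theorem, $K+K=K-K$ contains a neighbourhood of $0$. So the $n$-fold sum contains any given compact set for all large $n$.

Fix $\psi\in C_c^\infty(\mathbb R)$ and $C\in\mathcal C$. The function $\ell(\kappa)=\omega(C_\psi e^{i\kappa Q})$ is bounded and continuous, and for some $n_0$,
$$\int(i\kappa)^n\ell(\kappa)\,d\eta(\kappa)=\omega(C_\psi U^{(n)}(Q))=0\qquad(n\ge n_0).$$
The Fourier transform of the measure $\kappa^{n_0}\ell\,d\eta$ is analytic in a strip, and all its derivatives vanish at $0$. This measure is therefore zero, so $\ell=0$ on $\mathrm{supp}\,\eta\setminus\{0\}$. As $\psi$ and $C$ are arbitrary, $e^{i\kappa Q}\in\mathcal N$ for all $\kappa\in\mathrm{supp}\,\eta$. In particular $U(Q)\in\mathcal N$.

Let $X\in\mathcal X$. Then $\alpha_t(X)$ commutes with $\alpha_s(U(Q))$ for all $s,t$. The Dyson series for $\tau$, viewed as the perturbation of $\alpha$ by $-U(Q)$, thus reduces to its first term:
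$$\tau_t(X)=\alpha_t(X).\tag{3.12}$$
Since $U$ is not constant, there is $\kappa\ne0$ with $e^{i\kappa Q}\in\mathcal N$. By (3.12), $X$ commutes with $\tau_t(e^{i\kappa Q})=W(\kappa e^{ith}w)$ for all $t$.

The set of $f$ such that $[X,W(f)]=0$ is a closed subgroup of $\mathfrak h$. For all real $s,t$ it therefore contains
$$\lim_{n\to\infty}n\kappa\big(e^{i(t+s/n)h}-e^{ith}\big)w=s\kappa\,ihe^{ith}w.$$
The real span of these vectors is dense. Indeed, suppose that $\mathrm{Re}\int ik\bar f(k)e^{ikt}d\mu(k)=0$ for all $t$. The positive and negative frequency parts of this function vanish separately, so $f=0$.

Thus $X$ commutes with all Weyl operators. Since $\mathfrak M$ is a factor, $X$ is a scalar. $\square$

## 4. Proof of Theorem 2.1: Polynomial Potentials

Let $U_j=j(1-e^{-U/j})$. These functions increase to $U$, and each is a constant plus a Schwartz function. We identify $U_j$ with the operator $U_j(Q)$.

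**Lemma 4.1.** *The states $\omega_{U_j}$ converge in norm to a faithful normal state $\omega$. For $A\in\mathfrak M$, $\tau^{U_j}_t(A)$ converges $\sigma$-strongly to $\alpha_t(A)$, where $\alpha$ is the dynamics for which $\omega$ is $\beta$-KMS. The laws of $Q$ in the states $\omega_{U_j}$ and $\omega$ are all bounded by a fixed multiple of a Gaussian measure.*

*Proof.* See the Appendix.

We first show that
$$\mathrm{Gap}(Q)+K\subset\mathrm{Gap}(U''(Q)).\tag{4.1}$$
Apply (3.11) with $A=Q$, and with $\alpha_{-r}C$ in place of $C$. This gives $\Gamma_{C_\psi}(F,\alpha_rQ)=0$ for $r\ge0$. By (3.1), $r\mapsto\alpha_rQ$ is differentiable in $\mathcal L$ at $r=0$, with derivative $\varphi(ihw)$. So by (3.2),
$$0=\Gamma_{C_\psi}(\varphi(ihw),F)=-i\|v\|^2\,\omega(C_\psi U''(Q)),$$
which proves (4.1).

The polynomial $U^{(p-1)}$ has degree one, so $\mathrm{Gap}(U^{(p-1)}(Q))=\mathrm{Gap}(Q)$. Use (3.10) $p-3$ times and then (4.1). We find that $\mathrm{Gap}(U''(Q))$ is stable under addition of the $(p-2)$-fold sum of $K$. Since $p$ is even and at least $4$, that sum contains a neighbourhood of $0$.

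By Proposition 3.6 it follows that $\mathrm{Gap}(U''(Q))=\mathbb R$. Then $\mathrm{Gap}(Q)=\mathbb R$ by (3.10), that is, $Q\in\mathcal N$.

If $Q^n\in\mathcal N$, then $\omega(CQ^{n+1})=\omega(C\,Q^n\,Q)=0$ for all $C\in\mathcal C$. Hence $Q^{n+1}\in\mathcal N$ by Lemma 3.2. The law of $Q$ has Gaussian tails, so polynomials are dense in its $L^2$ space. Therefore every bounded function of $Q$ belongs to $\mathcal N$.

It remains to recover (3.12). Fix $X\in\mathcal X$ and $t$. For $l>j$, the dynamics $\tau^{U_l-U_j}$ is the perturbation of $\tau^{U_l}$ by $-U_j$. Let $l\to\infty$ in its Dyson series. By Lemma 4.1 every commutator term tends strongly to zero, because $\alpha_t(X)$ commutes with all $\alpha_s(U_j)$. So
$$\tau_t^{U_l-U_j}(X)\to\alpha_t(X)\qquad(l\to\infty).$$

On the other hand, by (A.2) the relative entropy of $\omega_{U_l-U_j}$ with respect to $\omega_0$ is at most $\beta\,\omega_0(U(Q)-U_j)$. Hence $\omega_{U_l-U_j}\to\omega_0$ in norm as $j\to\infty$, uniformly in $l>j$. Choose $l=l(j)$ growing fast enough. Then $\tau_t^{U_l-U_j}(X)$ tends to $\alpha_t(X)$, and by fact (F3) of the Appendix it also tends to $\tau_t(X)$.

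This is (3.12). The rest of the argument in §3 applies without change. $\square$

## 5. Proof of Theorem 2.2

Extend $V_m$ by $\varepsilon$ outside the box, and let $h_m=(2V_m)^{1/2}$. Then $V_m\to V$ strongly, with spectra in $[\varepsilon,M]$. Hence $G(h_m)\to G(h)$ strongly for every continuous $G$ on $(0,\infty)$.

First let $A,B$ be local Weyl operators. Expand $A_m(t)$ and $\omega_{\beta,m}$ in powers of $U(Q)$ as in (F1), and insert the Fourier representation of $U$. The resulting series is dominated uniformly in $m$.

Each integrand is a Gaussian expectation of a product of Weyl operators at real and imaginary times. It has modulus at most one. It is also a continuous function of finitely many numbers $\langle u,G(h_m)u'\rangle$, with $u,u'$ finitely supported. By dominated convergence, $\omega_{\beta,m}(A_m(t)B)$ tends to the corresponding series for $\omega(\alpha_t(A)B)$.

The proof of the bound in Lemma 3.1 applies to $\omega_{\beta,m}$ uniformly in $m$. So the reduced density matrices on a fixed finite set of sites have bounded oscillator energy, and form a relatively compact set in trace norm. By the previous step they converge in trace norm to the restriction of $\omega$.

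Now approximate general local $A,B$ in $\|\cdot\|_\#$ by combinations of Weyl operators on the same sites. For large $m$ the errors are also small in the corresponding norm of $\omega_{\beta,m}$. The Schwarz inequality and stationarity then give the asserted convergence. Part (ii) follows from Theorem 2.1(ii).

For (i), put $Y_m=T^{-1}\int_0^TA_m(t)\,dt-\omega(A)$. Then
$$\int|\langle g_\zeta,Y_mg_\zeta\rangle|^2d\nu_m\le\int\|Y_mg_\zeta\|^2d\nu_m=\omega_{\beta,m}(Y_m^*Y_m).$$
As $m\to\infty$, the right side tends to
$$\Big\|\frac1T\int_0^T\alpha_t(A)\Omega\,dt-\omega(A)\Omega\Big\|^2.$$
This tends to zero as $T\to\infty$, by Theorem 2.1(i) and the mean ergodic theorem. $\square$

## 6. Proof of Theorem 2.3

In each case we check (H2), and show that $V$ is absolutely continuous on $\mathfrak k^\perp$.

(i) Let $V_\pm$ be the restrictions of $V$ to $\pm j\ge1$, and let $m_\pm$ be their Green functions at the sites $\pm1$. Then
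$$\langle e_0,(V-z)^{-1}e_0\rangle=\big(V_{00}-z-m_-(z)-m_+(z)\big)^{-1}.$$
On $(\varepsilon,\varepsilon+4)$ the boundary values of $m_-$ have positive imaginary part. Those of $m_+$ are almost everywhere finite, with non-negative imaginary part. This gives (H2).

Vectors in $\mathfrak k^\perp$ vanish at $0$, so $V$ acts on $\mathfrak k^\perp$ as $V_-\oplus V_+$. Since $V_-$ is absolutely continuous, a singular vector $f\in\mathfrak k^\perp$ is supported in $j\ge1$. If $j$ were the first point of its support, $V^jf$ would not vanish at $0$. Hence $f=0$.

(ii) We use two theorems of Jakšić and Last, valid for independent site variables with densities. First, if the cyclic subspaces of $e_i$ and $e_j$ are not orthogonal, then the restrictions of $V$ to them are almost surely unitarily equivalent [JL1]. Second, the singular spectrum of the Anderson model is almost surely simple [JL2].

The first theorem applies to every pair of sites, because $\langle e_i,V^ne_j\rangle\neq0$ for $n=|i-j|_1$. So the spectral measure of $e_0$ is almost surely of maximal type, which gives (H2). In a space with simple spectrum, a vector of maximal type is cyclic. Hence $\mathfrak k$ contains the singular subspace of $V$. $\square$

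## 7. Appendix

We use the following standard facts. Here $P,P'$ are self-adjoint elements of $\mathfrak M$.

**(F1)** [BR, §5.4.1]. The dynamics $\tau^P$ is given by the Dyson series of iterated commutators, and
$$\omega_P(A)=Z_P^{-1}\sum_{l\geq0}(-1)^l\int_{0\le s_1\le\dots\le s_l\le\beta}\omega_0\big(A\,\tau_{is_1}(P)\cdots\tau_{is_l}(P)\big)\,ds,\tag{A.1}$$
where $Z_P$ is the normalization. The integrands are defined by analytic continuation, and are bounded by $\|A\|\|P\|^l$.

**(F2)** [DJP, OP]. The relative entropy $\mathcal S\ge0$ is lower semicontinuous and decreases under restriction to subalgebras. It satisfies $\|\omega_1-\omega_2\|^2\le2\mathcal S(\omega_1|\omega_2)$, and
$$\mathcal S(\omega_P|\omega_{P'})+\mathcal S(\omega_{P'}|\omega_P)=\beta(\omega_P-\omega_{P'})(P'-P).\tag{A.2}$$

**(F3)** [Ta, Ch. IX]. Suppose that faithful normal states converge in norm to a faithful state. Then their vectors in the standard form converge in norm, and their modular groups converge $\sigma$-strongly on each element of $\mathfrak M$.

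**1. Proof of Lemma 4.1.** Let $q_s$ be the centred, $\beta$-periodic, stationary Gaussian process with covariance $\omega_0(Q\tau_{is}(Q))$, $0\le s\le\beta$. Inserting Fourier representations into (A.1) gives the Feynman–Kac formula (see [KL])
$$\omega_{U_j}(G(Q))=\frac{\mathbb E\big[G(q_0)\,e^{-\int_0^\beta U_j(q_s)ds}\big]}{\mathbb E\big[e^{-\int_0^\beta U_j(q_s)ds}\big]}.$$
Put $b=\beta\,\omega_0(U(Q))$. We have $U_j\geq0$, and by Jensen's inequality the denominator is at least $e^{-b}$. So the law of $Q$ is at most $e^b$ times that of $q_0$.

By dominated convergence, the right side of (A.2) for $P=U_j$ and $P'=U_l$ tends to zero as $j,l\to\infty$. Hence $\omega_{U_j}$ converges in norm to a normal state $\omega$, which inherits the Gaussian bound.

By (A.2), $\mathcal S(\omega_0|\omega_{U_j})\le b$ and $\mathcal S(\omega_{U_j}|\omega_0)\le b$. Both bounds pass to $\omega$ by lower semicontinuity. The first implies that $\omega$ is faithful, and (F3) completes the proof. $\square$

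**2. Proof of Lemma 3.1.** In both cases $\mathcal S(\omega|\omega_0)<\infty$. Under $\omega_0$, the field $\varphi(f)$ is a centred Gaussian variable of variance $\sigma^2\lesssim\|f\|^2$. Restrict both states to the algebra generated by $\varphi(f)$, and apply the classical entropy inequality to the function $y^2/4\sigma^2$. This gives
$$\omega(\varphi(f)^2)\le4\sigma^2\big(\mathcal S(\omega|\omega_0)+\log\sqrt2\big).$$
Thus $\varphi(f)=\lim_{a\to0}(W(af)-1)/ia$ in $\mathcal L$.

Real linearity and (3.2) follow by differentiating the Weyl relations and the identity
$$[W(af),G(Q)]=\big(G(Q-ac_f(0))-G(Q)\big)W(af).$$
In case (b), a polynomial $G$ is first approximated by smooth cutoffs, using Lemma 4.1.

For bounded $U$, Duhamel's formula gives
$$\big(\alpha_tW(e^{-ith}f)-W(f)\big)\Omega=i\int_0^t\alpha_s\Big(W(e^{-ish}f)\big(U(Q+c_f(s))-U(Q)\big)\Big)\Omega\,ds.$$
In case (b) this identity holds for each $U_j$, with the standard vector $\Omega_j$ of $\omega_{U_j}$, and it survives the limit. Indeed, by (F3), $\Omega_j\to\Omega$ and the unitary groups implementing the dynamics converge strongly. By the uniform Gaussian bound,
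$$\big(U_j(Q+c)-U_j(Q)\big)\Omega_j\to\big(U(Q+c)-U(Q)\big)\Omega,$$
boundedly for $c$ in compact sets.

Replace $f$ by $af$, divide by $ia$ and let $a\to0$. This gives (3.1) applied to $\Omega$, and therefore (3.1) itself. $\square$

**3. Proof of Lemma 3.5.** Let $\gamma$ be analytic in the upper half-plane, with real part equal to the Poisson integral of the indicator function of $\mathbb R\setminus K_1$. Put
$$D=\{z:\mathrm{Re}\,\gamma(z)<1/5\}.$$
This set is open. It is non-empty because $\mathrm{Re}\,\gamma$ has boundary value zero almost everywhere on $K_1$.

The function $E_n(z)=e^{-n\gamma(z)}/(z+i)$ lies in the Hardy space $H^2$. Its boundary modulus is $1/|k+i|$ on $K_1$ and $e^{-n}/|k+i|$ elsewhere. Define
$$b_n(r)=\frac1{2\pi}\int_{\mathbb R}E_n(k)e^{-ikr}dk,\qquad c_n(r)=\frac1{2\pi}\int_{K_1}E_n(k)e^{-ikr}dk.$$
By the Paley–Wiener theorem, $b_n$ vanishes on $\mathbb R_-$ and $\hat b_n=E_n$. By Plancherel's theorem, $\|c_n\|_2\le1$ and $\|c_n-b_n\|_2\le e^{-n}$. This proves the first two bounds. For $z\in D$,
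$$|\hat c_n(z)|\ge\frac{e^{-n/5}}{|z+i|}-\frac{e^{-n}}{\sqrt{2\,\mathrm{Im}\,z}},$$
which proves the third. $\square$
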